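\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,url}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Nn}{\mathbf{N}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\eps}{\varepsilon}
\newcommand{\coef}[2]{\operatorname{coef}_{#1}\bigl(#2\bigr)}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Quasi-linear algorithms for algebraic transforms over finite fields}
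\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  An algebraic correspondence of bounded degree between two
  $d$-dimensional varieties over $\Fq$ defines a matrix with about $q^d$
  rows and columns. We prove that every such matrix can be applied to an
  integer vector in $q^d(\log q)^{O(1)}$ bit operations. The algorithm is
  deterministic and exact, works over all finite fields, and requires
  neither symmetry nor smoothness.
  \par
  Applications include Radon transforms along arbitrary families of
  curves, character sum kernels, counting solutions of equations in
  product sets, and the principal series part of the Fourier transform on
  split finite reductive groups.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General context}

Many linear operators of number theory and combinatorics act on functions
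on a vector space or a variety over a finite field. Some typical examples
are:
\begin{enumerate}
\item additive or multiplicative convolution with an algebraic set;
\item Radon transforms, which sum a function over each member of a family
  of lines, curves or hypersurfaces;
\item matrices of character values such as $\chi(F(x,y))$, which underlie
  bilinear character sums and graphs of Paley type;
\item averages over conjugacy classes or unipotent cosets in a finite group
  of Lie type.
\end{enumerate}

All of them are built from operators of one kind. Given a closed subvariety
$Z$ of $\Aa^d\times\Aa^d\times\Aa^e$ over $\Fq$ and a function $f$ on
$\Fq^d$, put
\begin{equation}\label{eq-transform}
  T_Zf(y)=\sum_{x\in\Fq^d}K_Z(x,y)f(x),\qquad
  K_Z(x,y)=|\{z\in\Fq^e\mid (x,y,z)\in Z\}|.
\end{equation}
We call $T_Z$ an \emph{algebraic transform}. Its matrix has size $N=q^d$.
Once the entries are known, the definition computes $T_Zf$ in about $N^2$
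operations, while $N$ operations are needed just to read $f$. In the first
example, the fast Fourier transform closes this gap up to logarithms. The
problem we consider is the following: \emph{does every algebraic transform
  of bounded degree have an algorithm of cost $N^{1+o(1)}$?}

Over the real numbers, the fast multipole method~\cite{gr} and the
butterfly algorithm for Fourier integral operators~\cite{cdy} give
approximate algorithms of this speed for large classes of kernels without
symmetry. They use the fact that such a kernel is nearly of low rank on
suitable pairs of boxes. A finite field has no evident substitute for these
boxes.

Over finite fields, the quasi-linear algorithms known to us depend on a
group structure or on sparsity. More generally, deciding which dense
matrices with a short description can be applied quickly is a well-known
problem; see De Sa, Gu, Puttagunta, R\'e and Rudra~\cite{desa}, who unify
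low displacement rank with orthogonal polynomial transforms. Anand, van den
Brand and McCarty~\cite{abm} obtain the cost $N^{2-1/v}$, up to logarithms
and after preprocessing, for Boolean matrices of VC-dimension $v$. This is
far from linear for large $v$, and the VC-dimension of Paley graphs is
unbounded.

We have not seen the question above stated as a conjecture. To our
knowledge, it was open already for the kernel $\chi(F(x,y))$, with $\chi$
the Legendre symbol and $F$ a general polynomial in two variables, and for
the Radon transform along a general two-parameter family of plane curves.
We show that the answer is always positive.

\subsection{Main statements}

We say that a closed subvariety of an affine space over $\Fq$ has
\emph{complexity $\leq c$} if it is given to us by at most $c$ equations of
degree $\leq c$ in at most $c$ variables. It may be singular or reducible.

\begin{theorem}[Fast algebraic transforms]\label{th-main}
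  Let $c\geq1$ be an integer. There exist a constant $A$ and a
  deterministic algorithm with the following property. Its input is
  \begin{enumerate}
  \item a finite field $\Fq$,
  \item a subvariety $Z\subset\Aa^d\times\Aa^d\times\Aa^e$ of complexity
    $\leq c$, with $d\geq1$ and $e\geq0$,
  \item a function $f\colon\Fq^d\to\Zz$ with $|f|\leq q^c$.
  \end{enumerate}
  Its output is the list of the integers $T_Zf(y)$ for $y\in\Fq^d$, and it
  uses $\ll_c q^d(\log q)^A$ bit operations.
\end{theorem}

\begin{remark}
  (1) The exponent $d$ is optimal, since there are $q^d$ output values. The
  bound is uniform in the characteristic. The constant $A$ depends on $c$,
  and we have not tried to make it small.

  (2) Larger values of $f$ are handled by expanding them in base $q$, and
  complex values by rounding. If $x$ and $y$ have different numbers of
  coordinates, one adds dummy variables and takes the larger number for $d$.
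\end{remark}

The affine spaces may be replaced by arbitrary varieties. The cost then
depends on their dimension, and not on that of the ambient space.

\begin{theorem}[Fast transforms between varieties]\label{th-varieties}
  Let $c\geq1$ be an integer. Let $X,Y\subset\Aa^m$ and
  $Z\subset\Aa^m\times\Aa^m\times\Aa^e$ have complexity $\leq c$, and
  assume that $X$ and $Y$ have dimension $\leq d$, where $1\leq d\leq m$.
  Given the lists of points $X(\Fq)$ and $Y(\Fq)$ and a function
  $f\colon X(\Fq)\to\Zz$ with $|f|\leq q^c$, one can compute
  \[
    T_Zf(y)=\sum_{x\in X(\Fq)}K_Z(x,y)f(x)
  \]
  for all $y\in Y(\Fq)$, deterministically, in $\ll q^d(\log q)^{O(1)}$ bit
  operations. The implied constants depend only on $c$.
\end{theorem}

Both theorems rest on a statement about polynomials which has nothing to do
with finite fields. Let $x$, $y$, $z$ be tuples of $d$, $d$ and $e$
variables. For $P\in R[x,y,z]$, we write $\coef{x^az^b}{P}\in R[y]$ for the
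coefficient of $x^az^b$.

\begin{theorem}[Contraction of a power]\label{th-power}
  Fix $d\geq1$, $e\geq0$ and $D\geq1$. Let $R$ be a commutative ring, let
  $F\in R[x,y,z]$ have degree $\leq D$, and let $M\geq1$. Given
  $b\in[0,DM]^e$ and elements $\alpha_a\in R$ for $a\in[0,DM]^d$, one can
  compute the polynomial
  \[
    (D+1)^M\,M!\sum_{a}\alpha_a\coef{x^az^b}{F^M}\in R[y]
  \]
  with $\ll M^d(\log 2M)^{O(1)}$ operations in $R$.
\end{theorem}

Note that $F^M$ has in general about $M^{2d+e}$ coefficients, of which
about $M^{2d}$ occur in this sum. The algorithm never computes them.

\begin{remark}\label{rm-credit}
  Our tools come from $p$-adic point counting and from computer algebra.

  (1) Writing a point count through a product of Frobenius twists goes back
  to Dwork~\cite{dwork}, and was made algorithmic by Lauder and
  Wan~\cite{lw}. We use Harvey's version~\cite{harvey}, which involves only
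  powers of the defining polynomial. The polynomial of
  Lemma~\ref{lm-amplify} is of the ``modulus-amplifying'' type used by
  Beigel and Tarui~\cite{bt}. Kontsevich~\cite{kontsevich} interprets
  Dwork's product as a $p$-adic lattice model with one site for each twist,
  and this is also the point of view of Section~\ref{sec-two}.

  (2) Lemma~\ref{lm-recurrence} is a variant of Harvey's deformation
  recurrence~\cite{harvey}, which passes from the powers of a Fermat
  polynomial to those of $F$ for a fixed block of coefficients. We take a
  Fermat polynomial of degree \emph{one more} than that of $F$. Each step
  can then also move the block, in a direction of our choice, and this is
  what lets different coefficients share their work.

  (3) For a recurrence in a single index, the divide-and-conquer scheme of
  Section~\ref{ssec-merge} is that of the fast polynomial transforms of
  Driscoll, Healy and Rockmore~\cite{dhr}; see also~\cite{desa}. A related
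  contraction problem, with one variable on each side, is solved by another
  method in the power series composition algorithm of Kinoshita and
  Li~\cite{kl}.
\end{remark}

\begin{remark}
  The method has two limitations. It computes integers from their residues
  modulo a power of the characteristic, so it bounds bit complexity and
  does not produce small linear circuits over $\Cc$. For the same reason,
  it does not give the same bound for kernels involving characters of
  unbounded order, such as $\exp(2i\pi F(x,y)/p)$ for a large prime $p$.
\end{remark}

\subsection*{Notation.}
We write $\Nn=\{0,1,\ldots\}$, and intervals are intervals of integers. For
an integer vector $u$, we denote by $|u|$ the sum of its coordinates. We
use multi-index notation, with $0^0=1$. Constants implied by $\ll$ and
$O(\cdot)$ depend only on the parameters declared to be fixed, namely $c$,
or $(d,e,D)$.

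Bit operations are counted on a random access machine with logarithmic
cost. An \emph{operation in a ring} is an addition, subtraction or
multiplication. In all our algorithms, the handling of indices adds only
logarithmic factors. We write $q=p^n$, and $\Fq$ is given as
$\Fp[t]/(\varphi)$ with $\varphi$ monic and irreducible.

\section{Examples of fast transforms and applications}

\subsection{Radon transforms and incidences}

Let $F\in\Fq[x_1,x_2,y_1,y_2]$ have bounded degree, and let $C_y$ be the
zero set of $F(\cdot,y)$ in $\Fq^2$. Summing a function over each of the
$q^2$ sets $C_y$ directly takes in general about $q^3$ additions.
Theorem~\ref{th-main}, with $d=2$ and $e=0$, reduces the cost to
$q^2(\log q)^{O(1)}$. In particular, for any set $S\subset\Fq^2$, we obtain
in that time all the numbers $|S\cap C_y|$, hence the number of incidences
between $S$ and any set of curves of the family. For a $d$-parameter family
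of hypersurfaces in $\Aa^d$, the exponent drops from $2d-1$ to $d$.

\subsection{Character sums}

\begin{corollary}
  Fix $c\geq1$. Let $g,h\in\Fq[x,y,z]$ have degree $\leq c$, where
  $2d+e\leq c$. Let $\chi$ be a multiplicative character of order
  $r\leq c$, with $\chi(0)=0$. Let $\psi$ be an additive character, assumed
  trivial if $p>c$. For $f\colon\Fq^d\to\Zz$ with $|f|\leq q^c$, the sums
  \[
    \sum_{x\in\Fq^d}f(x)\sum_{z\in\Fq^e}\chi(g(x,y,z))\,\psi(h(x,y,z))
  \]
  can be computed for all $y\in\Fq^d$, as integral combinations of roots of
  unity, in $\ll q^d(\log q)^{O(1)}$ bit operations.
\end{corollary}

\begin{proof}
  The two characters take boundedly many values. It is therefore enough to
  compute, for given $a\in\Fq^\times$ and $a'\in\Fq$, the sum of $f(x)$
  over the pairs $(x,z)$ with $\chi(g)=\chi(a)$ and $\psi(h)=\psi(a')$.
  The system $aw_1^r=g$, $w_1w_2=1$ has $r$ solutions if $\chi(g)=\chi(a)$,
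  and none otherwise. If $\psi(t)=\exp(2i\pi\Tr(bt)/p)$ with $b\neq0$, the
  equation $w_3^p-w_3=b(h-a')$ has $p$ solutions if $\psi(h)=\psi(a')$, and
  none otherwise. We append the $w_i$ to $z$ and apply
  Theorem~\ref{th-main}.
\end{proof}

For instance, the $p\times p$ matrix of Legendre symbols of any polynomial
$F(x,y)$ of bounded degree can be applied to a vector in time
$p(\log p)^{O(1)}$.

\subsection{Equations in product sets}

An equation $x_1+\cdots+x_k=0$, with each $x_i$ restricted to a given set,
can be solved by meeting in the middle, because its variables separate.
They do not separate in a general polynomial equation (see~\cite{barba} for
the case of three real variables), and enumeration over $\Fq$ costs about
$q^{k-1}$. Nevertheless, we have:

\begin{corollary}
  Fix $c\geq1$. Let $V\subset\Aa^k\times\Aa^e$ have complexity $\leq c$,
  with $k\geq 1$, and let $A_1,\ldots,A_k$ be arbitrary subsets of $\Fq$.
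  The number of points $(x,z)\in V(\Fq)$ with
  $x\in A_1\times\cdots\times A_k$ can be computed in
  $\ll q^{\lceil k/2\rceil}(\log q)^{O(1)}$ bit operations.
\end{corollary}

\begin{proof}
  Adding a variable restricted to $\{0\}$ if necessary, we may assume that
  $k=2d$. Apply $T_V$ to the characteristic function of
  $A_1\times\cdots\times A_d$, and sum the result over
  $A_{d+1}\times\cdots\times A_{2d}$.
\end{proof}

For example, let $q\equiv1\bmod4$, let $A_i=A$ for all $i$, and take the
equations $z_{ij}^2=x_i-x_j$ and $z_{ij}z'_{ij}=1$ for $i<j$. The count is
$k!\,2^{k(k-1)/2}$ times the number of $k$-cliques in the subgraph of the
Paley graph induced on $A$. Thus the $4$-cliques of any induced subgraph
can be counted in time $q^2(\log q)^{O(1)}$.

\subsection{Groups of Lie type}

Fix a split connected reductive group $\mathbf{G}$ of positive dimension
over $\Zz$, with a Borel subgroup $\mathbf{B}=\mathbf{T}\mathbf{U}$, and
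write $G$, $B$, $T$, $U$ for the groups of $\Fq$-points. Hsu and
Umans~\cite{hu} compute the Fourier transform on $G$ in
$|G|^{\omega/2+o(1)}$ arithmetic operations, where $\omega$ is the exponent
of matrix multiplication, and Umans~\cite{umans} extends this to all finite
groups. A quasi-linear algorithm for $\mathrm{SL}_2(\Fq)$ is given
in~\cite{sl2}. For the principal series, we obtain a quasi-linear bound in
every type.

\begin{corollary}
  Fix $\mathbf{G}$ and $c\geq1$. For a character $\theta$ of $T$, let
  $I_\theta$ be the representation of $G$ induced from the corresponding
  character of $B$. Given $f\colon G\to\Zz$ with $|f|\leq q^c$, the
  matrices of $\sum_gf(g)I_\theta(g)$, in the bases given by the Bruhat
  decomposition, can be computed for all $\theta$, with error $\leq q^{-c}$
  in each entry, in $\ll|G|(\log q)^{O(1)}$ bit operations.
\end{corollary}

\begin{proof}
  The cosets $G/B$ have representatives $u\dot w$, where $w$ runs over the
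  Weyl group and $u$ over the rational points of a subgroup $\mathbf{U}_w$
  of $\mathbf{U}$. The entry indexed by two representatives $g_1$, $g_2$ is
  \[
    \sum_{t\in T}\theta(t)H(g_1,g_2,t),\qquad
    H(g_1,g_2,t)=\sum_{u\in U}f(g_1tug_2^{-1}).
  \]
  On each pair of Bruhat cells, $f\mapsto H$ is an algebraic transform from
  $\mathbf{G}$ to
  $\mathbf{U}_{w_1}\times\mathbf{U}_{w_2}\times\mathbf{T}$. The latter has
  dimension at most $2\dim\mathbf{U}+\dim\mathbf{T}=\dim\mathbf{G}$. Since
  $q^{\dim\mathbf{G}}\ll|G|$, Theorem~\ref{th-varieties} computes $H$ in
  the stated time. It remains to perform $|G/B|^2\ll|G|/|T|$ numerical fast
  Fourier transforms on the abelian group $T$, with $O(\log q)$ bits of
  precision.
\end{proof}

We make no claim about the other series of representations.

\section{Two explicit examples}

The proof combines two mechanisms. Each can be seen in a simple case,
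modulo $p$.

\subsection{Legendre polynomials}

Let $p$ be odd, let $\chi$ be the Legendre symbol, and let $F=1-2xy+x^2$.
Modulo $p$, we have $F^{(p-1)/2}=\sum_{a<p}P_a(y)x^a$, where $P_a$ is the
$a$-th Legendre polynomial. Hence
\[
  \sum_{x\in\Fp}f(x)\chi(F(x,y))\equiv\sum_{a<p}\mu(a)P_a(y)\bmod p,
  \qquad \mu(a)=\sum_{x\in\Fp}f(x)x^a.
\]
The recurrence $(a+1)P_{a+1}=(2a+1)yP_a-aP_{a-1}$ shows that a sum over $L$
consecutive values of $a$ is a combination of just two Legendre
polynomials, with coefficients of degree $<L$ in $y$. Merging adjacent
intervals gives a fast algorithm. Section~\ref{sec-one} finds a recurrence
of this kind for any $F$, in any number of variables.

\subsection{Kronecker powers}

Let $q=2^n$ and $F=1+x+y$. The characteristic function of the set $F\neq0$
is given modulo $2$ by
\[
  F^{q-1}=\prod_{j<n}(1+x^{2^j}+y^{2^j}).
\]
The matrix of coefficients of this polynomial is the $n$-th Kronecker power
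of $\bigl(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\bigr)$. Yates's
algorithm~\cite{yates} applies it one binary digit at a time. For general
$F$, the digits interact through carries, and Section~\ref{sec-two} shows
that these cost little.

\section{Fast transforms: general strategy}\label{sec-strategy}

Fix a monic lift $\widetilde\varphi\in\Zz[t]$ of $\varphi$, and for
$\lambda\geq1$ put
\[
  R_\lambda=(\Zz/p^\lambda\Zz)[t]/(\widetilde\varphi).
\]
This is a local ring with maximal ideal $(p)$ and residue field $\Fq$. For
$\xi\in\Fq$, let $[\xi]\in R_\lambda$ be its Teichm\"uller representative,
which is the $q^\lambda$-th power of any lift of $\xi$. We use the same
notation for tuples. A ring operation, the inversion of a unit and the
computation of $[\xi]$ each take $\ll(\lambda\log q)^{O(1)}$ bit
operations. Since $\xi\mapsto[\xi]$ is multiplicative, we have for
$b\in\Nn$
\begin{equation}\label{eq-orth}
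  \sum_{\xi\in\Fq}[\xi]^b=
  \begin{cases}
    q&\text{if } b=0,\\
    q-1&\text{if } b>0\text{ and } q-1\mid b,\\
    0&\text{otherwise.}
  \end{cases}
\end{equation}

We will prove the following weighted form of Theorem~\ref{th-main}. The
weight is needed only in Section~\ref{sec-varieties}.

\begin{theorem}\label{th-weighted}
  Fix $c\geq1$. Let $Z\subset\Aa^d\times\Aa^d\times\Aa^e$ have complexity
  $\leq c$, with $d\geq1$. Let $\gamma\in\Nn^e$ with $|\gamma|\leq c$, and
  let $\lambda\geq1$. Given $f\colon\Fq^d\to R_\lambda$, one can compute
  \[
    \sum_{\substack{x,z\\(x,y,z)\in Z(\Fq)}}f(x)[z]^\gamma\in R_\lambda
  \]
  for all $y\in\Fq^d$ in $\ll q^d(\lambda\log q)^{O(1)}$ bit operations.
\end{theorem}

Theorem~\ref{th-main} follows by taking $\gamma=0$ and $\lambda=2cn+2$.
Indeed $|T_Zf|\leq q^{2c}<p^\lambda/2$, so these integers are determined by
their residues, and $\lambda\ll\log q$.

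We need two elementary lemmas.

\begin{lemma}\label{lm-amplify}
  Let $a\in R_\lambda$ be congruent modulo $p$ to $\delta\in\{0,1\}$. Then
  \[
    \sum_{i=1}^{\lambda}(-1)^{i-1}\binom{\lambda}{i}a^{\lambda i}=\delta.
  \]
\end{lemma}

\begin{proof}
  The sum is $1-(1-a^\lambda)^\lambda$. If $\delta=0$ then $a^\lambda=0$,
  and if $\delta=1$ then $(1-a^\lambda)^\lambda=0$.
\end{proof}

\begin{lemma}\label{lm-standard}
  Fix $d\geq1$. Let $R$ be a commutative ring, let $N\geq2$, and let
  $\Omega\subset R$ have at most $N$ elements. Each of the following tasks
  takes $\ll N^d(\log N)^{O(1)}$ operations in $R$:
  \begin{enumerate}
  \item multiplying two polynomials in $d$ variables, of degree $<N$ in
    each;
  \item evaluating such a polynomial at all points of $\Omega^d$;
  \item computing $\sum_{\xi\in\Omega^d}f(\xi)\xi^a$ for all
    $a\in[0,N-1]^d$, given $f\colon\Omega^d\to R$.
  \end{enumerate}
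\end{lemma}

\begin{proof}
  Part (1) follows by Kronecker substitution from the theorem of Cantor and
  Kaltofen~\cite{ck}, which multiplies polynomials of degree $<N$ in one
  variable over any ring with $\ll N(\log N)^2$ operations.

  For (2) and (3), we treat one coordinate at a time, so we may assume that
  $d=1$. Then (2) is the remainder tree algorithm~\cite[Ch.\,10]{vzg},
  which divides only by monic polynomials. The sums in (3) are the first
  $N$ coefficients of the series $\sum_\xi f(\xi)/(1-\xi t)$. We add these
  fractions along a binary tree, and invert the resulting denominator,
  whose constant term is $1$, by Newton iteration~\cite[Ch.\,9]{vzg}.
\end{proof}

The algorithm for Theorem~\ref{th-weighted} has four steps.

\medskip
\noindent\textbf{Step 1} (\emph{Lifting}).
By inclusion-exclusion, the characteristic function of $Z(\Fq)$ is a signed
sum of at most $2^c$ characteristic functions of sets $\{F\neq0\}$, where
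$F$ runs over the products of subsets of the defining equations. So we may
replace $Z$ by one such set. Choose $D\in\{c^2,c^2+1\}$ with $p\nmid D+1$.
Then $\deg F\leq D$.

For $0\leq j<n$, raise the coefficients of $F$ to the power $p^j$, and lift
the result to a polynomial $F_j\in R_\lambda[x,y,z]$ of degree $\leq D$.
For $\xi\in\Fq^{2d+e}$, the element
\[
  \prod_{j<n}F_j\bigl([\xi]^{p^j}\bigr)^{p-1}
\]
reduces modulo $p$ to $F(\xi)^{q-1}$, which is $1$ if $F(\xi)\neq0$ and $0$
otherwise. By Lemma~\ref{lm-amplify}, it is enough to compute, for
$\lambda$ values of $s$ with $1\leq s\leq\lambda^2$, the sums
\begin{equation}\label{eq-lifted}
  \sum_{x\in\Fq^d}\sum_{z\in\Fq^e}f(x)[z]^\gamma P([x],[y],[z]),
\end{equation}
where
\begin{equation}\label{eq-p}
  P=P_0\cdots P_{n-1},\qquad
  P_j=F_j(x^{p^j},y^{p^j},z^{p^j})^M,\qquad M=s(p-1).
\end{equation}
We put $\Delta=sD$, so that $DM=\Delta(p-1)$ and $\deg P\leq\Delta(q-1)$.

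\medskip
\noindent\textbf{Step 2} (\emph{Moments}).
Let
\[
  \mu(a)=\sum_{x\in\Fq^d}f(x)[x]^a,\qquad
  \eta(b)=\sum_{z\in\Fq^e}[z]^{b+\gamma}.
\]
We compute $\mu(a)$ for all $a\in[0,\Delta(q-1)]^d$ by
Lemma~\ref{lm-standard}\,(3). The values $\eta(b)$ are given
by~(\ref{eq-orth}). In the range $[0,\Delta(q-1)]^e$, they vanish outside
the set
\begin{equation}\label{eq-en}
  E_n=\{b\in[0,\Delta(q-1)]^e\mid b+\gamma\equiv0\bmod q-1\},
\end{equation}
which has at most $(\Delta+1)^e$ elements.

\medskip
\noindent\textbf{Step 3} (\emph{Contraction}).
Let $\Lambda\colon R_\lambda[x,y,z]\to R_\lambda[y]$ be the
$R_\lambda[y]$-linear map such that $\Lambda(x^az^b)=\mu(a)\eta(b)$. We
compute the polynomial $\Lambda(P)$.

\medskip
\noindent\textbf{Step 4} (\emph{Evaluation}).
The sum~(\ref{eq-lifted}) is the value of $\Lambda(P)$ at $[y]$. We obtain
all these values by Lemma~\ref{lm-standard}\,(2).

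\medskip
Steps 1, 2 and 4 cost $\ll q^d(\lambda\log q)^{O(1)}$ bit operations. Thus
Theorem~\ref{th-weighted} is reduced to the following statement about
Step~3.

\begin{proposition}\label{pr-contraction}
  Given the polynomials $F_j$ and the moments $\mu(a)$, one can compute
  $\Lambda(P)$ in $\ll q^d(s\lambda\log q)^{O(1)}$ bit operations.
\end{proposition}

\section{Fast contraction, I}\label{sec-one}

In this section we prove Theorem~\ref{th-power}, and deduce
Proposition~\ref{pr-contraction} for prime fields.

\subsection{Data}

We use the notation of Theorem~\ref{th-power}, together with the following:
\begin{itemize}
\item $k=d+e$ and $(X_1,\ldots,X_k)=(x,z)$, while $X_0$ is a new variable;
\item $\eps_0,\ldots,\eps_k$ is the standard basis of $\Zz^{k+1}$, and
  $\theta_i=X_i\,\partial/\partial X_i$;
\item $F$ is made homogeneous of degree $D$ in $X=(X_0,\ldots,X_k)$, so that
  its coefficients are elements of $R[y]$ of degree $\leq D$;
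\item $G=X_0^{D+1}+\cdots+X_k^{D+1}$;
\item $h=(k+1)D$ and $V=\{v\in\Nn^{k+1}\mid |v|=h\}$, a set of bounded size;
\item $w\in\Zz^{k+1}$ is a vector with $|w|=h+(D+1)M$, to be chosen below.
\end{itemize}

For $u\in\Nn^{k+1}$ with $\ell=|u|\leq M$, we define a column vector
$C(u)\in R[y]^V$ by
\begin{equation}\label{eq-c}
  C(u)_v=\kappa_\ell\,\coef{X^w}{X^{u+v}G^{M-\ell}F^{\ell}},\qquad
  \kappa_\ell=(D+1)^\ell\frac{M!}{(M-\ell)!}\in\Zz.
\end{equation}
The entries of $C(0)$ are zero or multinomial coefficients. When $|u|=M$,
the entries of $C(u)$ are coefficients of $F^M$, multiplied by
$\kappa_M=(D+1)^MM!$.

\subsection{Recurrence}

\begin{lemma}\label{lm-recurrence}
  Let $u\in\Nn^{k+1}$ with $|u|<M$, and let $0\leq j\leq k$. There is a
  square matrix $Q_j(u)$ over $R[y]$, with entries of degree $\leq D$ given
  by~\textup{(\ref{eq-row})} below, such that
  \[
    C(u+\eps_j)=Q_j(u)C(u).
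  \]
\end{lemma}

\begin{proof}
  Let $\ell=|u|$ and $v\in V$. Since $|v+\eps_j|=(k+1)D+1$, some coordinate
  of $v+\eps_j$ is at least $D+1$. Let $i$ be the first such index, and
  write
  \[
    v+\eps_j=v'+(D+1)\eps_i,\qquad v'\in\Nn^{k+1},\quad |v'|=h-D.
  \]
  Put $H=X^{u+v'}G^{M-\ell}F^{\ell+1}$. As $\theta_iG=(D+1)X_i^{D+1}$, the
  Leibniz rule gives
  \begin{align*}
    \theta_iH=(u_i+v_i')H
    &+(D+1)(M-\ell)\,X^{u+\eps_j+v}G^{M-\ell-1}F^{\ell+1}\\
    &+(\ell+1)\,X^{u+v'}G^{M-\ell}F^{\ell}\,\theta_iF.
  \end{align*}
  On the other hand, $\coef{X^w}{\theta_iH}=w_i\coef{X^w}{H}$. It follows
  that
  \begin{equation}\label{eq-leibniz}
    (D+1)(M-\ell)\coef{X^w}{X^{u+\eps_j+v}G^{M-\ell-1}F^{\ell+1}}
    =\coef{X^w}{X^uG^{M-\ell}F^\ell J},
  \end{equation}
  where
  \begin{equation}\label{eq-row}
    J=X^{v'}\bigl((w_i-u_i-v'_i)F-(\ell+1)\theta_iF\bigr).
  \end{equation}
  The polynomial $J$ is homogeneous of degree $h$ in $X$, so it is a
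  combination of the monomials indexed by $V$, with coefficients in $R[y]$
  of degree $\leq D$. We take these coefficients as the row of $Q_j(u)$ of
  index $v$. Multiplying~(\ref{eq-leibniz}) by $\kappa_\ell$ gives the
  result, since $\kappa_{\ell+1}=(D+1)(M-\ell)\kappa_\ell$.
\end{proof}

\begin{remark}
  The recurrence involves no division, and in particular no discriminant of
  $F$. This is why singular members of the family need no separate
  treatment.
\end{remark}

\begin{lemma}\label{lm-path}
  Assume that the coordinates of $w$ are $O(M)$. Let $u,u'\in\Nn^{k+1}$
  satisfy $u\leq u'$ coordinatewise and $|u'|\leq M$, and put
  $r=|u'|-|u|$. With $\ll(r+1)^d(\log2M)^{O(1)}$ operations in $R$, one can
  compute a matrix $Q(u',u)$ over $R[y]$, with entries of degree
  $\leq Dr$, such that $C(u')=Q(u',u)C(u)$.
\end{lemma}

\begin{proof}
  Join $u$ to $u'$ by $r$ steps of the form $\eps_j$, and multiply the
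  corresponding matrices $Q_j$ along a binary tree. Forming each of them
  takes $\ll\log2M$ operations. At height $i$ in the tree, we perform
  $\ll r2^{-i}$ products of matrices of bounded size, with entries of
  degree $\ll2^i$ in $d$ variables. By Lemma~\ref{lm-standard}\,(1), this
  costs
  \[
    \ll r2^{-i}\,2^{id}(\log2M)^{O(1)}\ll r^d(\log2M)^{O(1)},
  \]
  since $d\geq1$ and $2^i\ll r$. There are $\ll\log2M$ heights.
\end{proof}

\subsection{Merging cubes}\label{ssec-merge}

We now prove Theorem~\ref{th-power}. Let $L$ be the largest power of $2$
such that $d(L-1)\leq M$. Then $L>M/(2d)$, so $[0,DM]^d$ is covered by a
bounded number of disjoint cubes of side $L$ in $\Nn^d$. We extend $\alpha$
by zero and treat each of these cubes separately.

Write the points of the cube as $a^*-t$, with $t\in[0,L-1]^d$. Choose
$w=(w_0,a^*,b)$, where $w_0$ is determined by $|w|=h+(D+1)M$. Its
coordinates are $O(M)$. Put
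\[
  u(t)=(M-|t|,\,t,\,0)\in\Nn\times\Nn^d\times\Nn^e,\qquad v^*=h\eps_0\in V.
\]
We have $|u(t)|=M$. The vector $w-u(t)-v^*$ has sum $DM$, and its last $k$
coordinates are $(a^*-t,b)$. Therefore $C(u(t))_{v^*}$ is $\kappa_M$ times
the coefficient of $x^{a^*-t}z^b$ in the $M$-th power of the original
polynomial $F$. (If the first coordinate of $w-u(t)-v^*$ is negative, both
are zero.) So our task is to compute
\begin{equation}\label{eq-goal}
  \sum_{t\in[0,L-1]^d}\alpha_{a^*-t}\,C(u(t))_{v^*}.
\end{equation}

Consider the dyadic subcubes $\Gamma=\tau+[0,2^i-1]^d$ of $[0,L-1]^d$,
where $\tau\in2^i\Nn^d$. To each of them, we attach the coordinatewise
minimum of the vectors $u(t)$ for $t\in\Gamma$, namely
\[
  u_\Gamma=\bigl(M-|\tau|-d(2^i-1),\,\tau,\,0\bigr)\in\Nn^{k+1}.
\]
It satisfies $|u_\Gamma|=M-d(2^i-1)$. By induction on $i$, we compute row
vectors $\rho_\Gamma\in R[y]^V$, with entries of degree $\leq Dd(2^i-1)$,
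such that
\begin{equation}\label{eq-invariant}
  \sum_{t\in\Gamma}\alpha_{a^*-t}\,C(u(t))_{v^*}=\rho_\Gamma\,C(u_\Gamma).
\end{equation}

If $\Gamma=\{t\}$, the vector $\rho_\Gamma$ has the entry $\alpha_{a^*-t}$
in position $v^*$ and zeros elsewhere. If $i\geq1$, then $\Gamma$ is the
disjoint union of $2^d$ dyadic cubes $\Gamma'$ of half its side. For each
of them, we have $u_\Gamma\leq u_{\Gamma'}$ and
$|u_{\Gamma'}|-|u_\Gamma|=d2^{i-1}$. We put
\[
  \rho_\Gamma=\sum_{\Gamma'}\rho_{\Gamma'}\,Q(u_{\Gamma'},u_\Gamma).
\]
By Lemma~\ref{lm-path}, this vector satisfies~(\ref{eq-invariant}), and its
entries have degree at most
\[
  Dd(2^{i-1}-1)+Dd2^{i-1}=Dd(2^i-1).
\]

By Lemmas~\ref{lm-path} and~\ref{lm-standard}\,(1), computing $\rho_\Gamma$
from the $\rho_{\Gamma'}$ takes $\ll2^{id}(\log2M)^{O(1)}$ operations.
There are $(L/2^i)^d$ cubes of side $2^i$ and $\ll\log2M$ values of $i$, so
the total is $\ll M^d(\log2M)^{O(1)}$.

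For the full cube $\Gamma$, the sum~(\ref{eq-goal}) equals
$\rho_\Gamma\,Q(u_\Gamma,0)\,C(0)$. Each non-zero entry of $C(0)$ is a
product of at most $k$ binomial coefficients $\binom{M'}{M''}$ with
$M'\leq M$. Their images in $R$ can be read from the polynomials
$(1+t)^{M'}\in R[t]$, which repeated squaring yields in
$\ll M(\log2M)^{O(1)}$ operations. A last application of
Lemmas~\ref{lm-path} and~\ref{lm-standard}\,(1) then
gives~(\ref{eq-goal}) within the required cost. This proves
Theorem~\ref{th-power}.\qed

\subsection{Conclusion}

We return to the notation of Section~\ref{sec-strategy}, and remove the
factor $\kappa_M$.

\begin{corollary}\label{cor-digit}
  Assume that $p\nmid D+1$, and let $M=s(p-1)$. Let $F\in R_\lambda[x,y,z]$
  have degree $\leq D$. Given $b\in[0,DM]^e$ and $\alpha_a\in R_\lambda$
  for $a\in[0,DM]^d$, one can compute
  \[
    \sum_a\alpha_a\coef{x^az^b}{F^M}\in R_\lambda[y]
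  \]
  in $\ll p^d(s\lambda\log q)^{O(1)}$ bit operations.
\end{corollary}

\begin{proof}
  Write $\kappa_M=p^\nu\kappa'$ with $p\nmid\kappa'$. Then $\nu$ is the
  $p$-adic valuation of $M!$, so $\nu\leq M/(p-1)=s$. Lift $F$ and the
  $\alpha_a$ to $R_{\lambda+\nu}$, keeping the degree $\leq D$, and apply
  Theorem~\ref{th-power} over that ring. We obtain $p^\nu\kappa'$ times a
  lift of the desired polynomial. Dividing by $p^\nu$ gives a well-defined
  element of $R_\lambda[y]$, which we multiply by the inverse of $\kappa'$.
  Both $\nu$ and the residue of $\kappa'$ are found in one pass over the
  integers $\leq M$.
\end{proof}

If $q=p$, then $P=F_0^M$, and
\[
  \Lambda(P)=\sum_{b\in E_1}\eta(b)\sum_a\mu(a)\coef{x^az^b}{F_0^M}.
\]
Since $|E_1|\leq(\Delta+1)^e$, the corollary proves
Proposition~\ref{pr-contraction} for prime fields.

\section{Fast contraction, II}\label{sec-two}

We now prove Proposition~\ref{pr-contraction} for all $q=p^n$. It would not
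do to apply Theorem~\ref{th-power} with an exponent of size $q$, because
the factorial would then consume about $q/p$ digits of precision. Instead,
we contract the factors $P_j$ of~(\ref{eq-p}) one at a time, beginning with
the last. Each step shortens the range of exponents of $x$ by a factor $p$,
and lengthens that of $y$ by the same factor.

For $0\leq j\leq n$, let $I_j=[0,\Delta(p^j-1)]$. This interval has at most
$\Delta p^j$ elements. All exponents occurring in $P_j\cdots P_{n-1}$ are
multiples of $p^j$, and they are at most $\Delta(q-p^j)$. For $a\in I_j^d$
and $b\in I_j^e$, we may therefore define $\Phi_j(a,b)\in R_\lambda[y]$ by
\[
  \Phi_j(a,b)(y^{p^j})=\Lambda\bigl(x^az^bP_j\cdots P_{n-1}\bigr),
\]
and the exponents of $y$ in $\Phi_j(a,b)$ lie in $I_{n-j}^d$. At the two
ends, we have
\[
  \Phi_n(a,b)=\mu(a)\eta(b),\qquad \Phi_0(0,0)=\Lambda(P).
\]

Only a few values of $b$ matter. Recall the set $E_n$ of~(\ref{eq-en}). For
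$j<n$, let $E_j$ be the set of $b\in I_j^e$ which are congruent modulo
$p^j$ to an element of $E_n$.

\begin{lemma}\label{lm-sparse}
  For $0\leq j\leq n$, we have $|E_j|\leq(\Delta+1)^{2e}$, and
  $\Phi_j(a,b)=0$ unless $b\in E_j$.
\end{lemma}

\begin{proof}
  For $j=n$, this was seen in Step~2. Let $j<n$. A residue class modulo
  $p^j$ meets $I_j$ in at most $\Delta$ integers, so
  $|E_j|\leq\Delta^e|E_n|$. Every exponent of $z$ in
  $x^az^bP_j\cdots P_{n-1}$ lies in $I_n^e$ and is congruent to $b$ modulo
  $p^j$. If $b\notin E_j$, then $\eta$ vanishes on all of them.
\end{proof}

Thus the table of all non-zero $\Phi_j(a,b)$ contains at most
\[
  (\Delta p^j)^d\,(\Delta+1)^{2e}\,(\Delta p^{n-j})^d\ll s^{O(1)}q^d
\]
coefficients, whatever the value of $j$. The table for $j=n$ is known.
Since $n\ll\log q$, the next lemma completes the proof of
Proposition~\ref{pr-contraction}, and with it that of
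Theorems~\ref{th-weighted} and~\ref{th-main}.

\begin{lemma}
  For $0\leq j<n$, the table $\Phi_j$ can be computed from the table
  $\Phi_{j+1}$ in $\ll q^d(s\lambda\log q)^{O(1)}$ bit operations.
\end{lemma}

\begin{proof}
  Expanding $P_j$ in the variables $x$ and $z$, we get
  \begin{equation}\label{eq-digit}
    \Phi_j(a,b)(y)=\sum_{a',b'}\coef{x^{a'}z^{b'}}{F_j^M}(y)\;
    \Phi_{j+1}(a+p^ja',\,b+p^jb')(y^p),
  \end{equation}
  where the coordinates of $a'$ and $b'$ run over $[0,DM]=I_1$. The
  right-hand side is defined because $I_j+p^jI_1\subset I_{j+1}$.

  Fix the following data:
  \begin{itemize}
  \item an exponent $a\in I_j^d$;
  \item a pair $(b,b^+)\in E_j\times E_{j+1}$ such that $b'=(b^+-b)/p^j$
    belongs to $I_1^e$;
  \item an exponent $g\in I_{n-j-1}^d$.
  \end{itemize}
  For $a'\in I_1^d$, let $\alpha_{a'}\in R_\lambda$ be the coefficient of
  $y^g$ in $\Phi_{j+1}(a+p^ja',b^+)$. Using Corollary~\ref{cor-digit}, we
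  compute
  \[
    y^{pg}\sum_{a'}\alpha_{a'}\coef{x^{a'}z^{b'}}{F_j^M}.
  \]
  This polynomial has at most $(\Delta p)^d$ terms, which we add to the
  entry $(a,b)$ of a table initially equal to zero. By~(\ref{eq-digit}) and
  Lemma~\ref{lm-sparse}, once all the data have been treated, this table is
  $\Phi_j$.

  The number of choices of data is at most
  \[
    (\Delta p^j)^d\,(\Delta+1)^{4e}\,(\Delta p^{n-j-1})^d
    \ll s^{O(1)}p^{(n-1)d},
  \]
  and each of them costs $\ll p^d(s\lambda\log q)^{O(1)}$ bit operations.
\end{proof}

\section{Fast transforms between varieties}\label{sec-varieties}

We finally prove Theorem~\ref{th-varieties}. We project $X$ and $Y$ to
$\Aa^d$ with bounded fibers, and use the weights in
Theorem~\ref{th-weighted} to separate the points of each fiber.

We recall B\'ezout's inequality~\cite[Ex.\,12.3.1]{fulton}: the sum of the
degrees of the irreducible components of an intersection of projective
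varieties is at most the product of their degrees. Put $\delta=c^c$, and
for $t\in\Fq$ let $L_t=x_1+tx_2+\cdots+t^{m-1}x_m$.

\begin{lemma}\label{lm-noether}
  Let $X\subset\Aa^m$ have complexity $\leq c$ and dimension $\leq d$, and
  let $\Theta\subset\Fq$ have more than $(m-1)\delta$ elements. There exist
  $t_1,\ldots,t_d\in\Theta$ such that every fiber of
  $(L_{t_1},\ldots,L_{t_d})\colon X\to\Aa^d$ has at most $\delta$ points.
\end{lemma}

\begin{proof}
  We work over an algebraic closure of $\Fq$. By B\'ezout's inequality, the
  intersection of the closure of $X$ in $\Pp^m$ with any linear subspace
  has at most $\delta$ irreducible components. Let $X_\infty$ be its
  intersection with the hyperplane at infinity, which has dimension
  $\leq d-1$.

  A point at infinity is a zero of $L_t$ for at most $m-1$ values of $t$.
  We can therefore choose the $t_i\in\Theta$ successively, so that
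  $L_{t_i}$ does not vanish identically on any component of
  $X_\infty\cap\{L_{t_1}=\cdots=L_{t_{i-1}}=0\}$. After $d$ steps, this
  intersection is empty. The closure of a fiber then has no point at
  infinity, so the fiber is finite, and it has at most $\delta$ points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-varieties}]
  If $q\leq(m-1)\delta$, we compute the transform directly. Otherwise, fix
  a set $\Theta$ of $(m-1)\delta+1$ elements of $\Fq$. By trying all tuples
  in $\Theta^d$ on the given lists of points, we find linear maps
  $\pi,\pi'\colon\Fq^m\to\Fq^d$ whose fibers in $X(\Fq)$ and $Y(\Fq)$,
  respectively, have at most $\delta$ points. By Lemma~\ref{lm-noether},
  such maps exist, and both lists have at most $\delta q^d$ elements. As
  before, it is enough to compute $T_Zf$ in $R_\lambda$, with
  $\lambda=2cn+2$.

  Let $\Xi\subset\Fq^m$ be one of these fibers. For $\xi\in\Xi$, define
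  \[
    W_\xi=\prod_{\substack{\xi'\in\Xi\\\xi'\neq\xi}}
    \frac{x_i-[\xi'_i]}{[\xi_i]-[\xi'_i]}\in R_\lambda[x_1,\ldots,x_m],
  \]
  where in each factor $i$ is the first index such that $\xi_i\neq\xi'_i$.
  The denominators are units. The polynomial $W_\xi$ has degree $<\delta$,
  takes the value $1$ at $[\xi]$, and vanishes at $[\xi']$ for the other
  points $\xi'$ of $\Xi$.

  For $t\in\Fq^d$ and $\alpha\in\Nn^m$ with $|\alpha|<\delta$, let
  $f_\alpha(t)$ be the coefficient of $x^\alpha$ in $\sum_\xi f(\xi)W_\xi$,
  where $\xi$ runs over the fiber of $\pi$ above $t$ in $X(\Fq)$. Then
  \[
    f(x)=\sum_{|\alpha|<\delta}f_\alpha(\pi(x))[x]^\alpha
    \qquad\text{for } x\in X(\Fq).
  \]
  On the other side, for $t'\in\Fq^d$ and $\beta\in\Nn^m$ with
  $|\beta|<\delta$, put
  \[
    g_\beta(t')=\sum_{\substack{y\in Y(\Fq)\\\pi'(y)=t'}}[y]^\beta\,T_Zf(y).
  \]
  If $y\in Y(\Fq)$ and $W_y=\sum_\beta w_\beta x^\beta$ is the polynomial
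  attached to $y$ in its fiber, then
  $T_Zf(y)=\sum_\beta w_\beta\,g_\beta(\pi'(y))$. Both conversions take
  $\ll q^d(\log q)^{O(1)}$ bit operations.

  It remains to compute the $g_\beta$ from the $f_\alpha$. Let $Z'$ be the
  subvariety of $\Aa^d\times\Aa^d\times\Aa^{2m+e}$, with coordinates
  $(t,t',(x,y,z))$, defined by
  \[
    x\in X,\qquad y\in Y,\qquad (x,y,z)\in Z,\qquad \pi(x)=t,\qquad
    \pi'(y)=t'.
  \]
  Its complexity is bounded in terms of $c$, and we have
  \[
    g_\beta(t')=\sum_{|\alpha|<\delta}\
    \sum_{\substack{t,x,y,z\\(t,t',(x,y,z))\in Z'(\Fq)}}
    f_\alpha(t)\,[x]^\alpha[y]^\beta.
  \]
  For each of the boundedly many pairs $(\alpha,\beta)$, the inner sums are
  computed for all $t'$ by Theorem~\ref{th-weighted}, applied to $Z'$ and
  $f_\alpha$ with the weight $\gamma=(\alpha,\beta,0)$.
\end{proof}

\end{document}
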